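\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}

\begin{document}
\title{Conjugacy of translationally invariant pure states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify translationally invariant pure states of
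$\bigotimes_{\Z^\nu}M_d$ up to automorphisms commuting with the
translations, within a class that contains all unique ground states
(gapped or not) and all gapped ground states of finite-range
interactions, and all split states of the chain. The mean entropy is a
complete invariant. In particular the ground states of the critical $XX$
chain and of the toric code are conjugate to product states. The
conjugacy class of a pure product state is residual in the space of all
invariant states. Every invariant pure state, without further
hypothesis, is the composition of a pure product state with an
endomorphism commuting with the translations.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{Intro}

We take up three questions on the pure states of a quantum spin system:
\begin{enumerate}
\item When can one translationally invariant pure state be carried into
another by an automorphism which respects the translations?
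\item What does a typical translationally invariant state look like?
\item Is there one construction which yields every translationally
invariant pure state, starting from a product state?
\end{enumerate}

Let $\A=\bigotimes_{\Z^\nu}M_d$, where $d\ge2$ and $\nu\ge1$, and let
$\lambda$ be the action of $\Z^\nu$ by translations. A state is
\emph{invariant} if it is fixed by $\lambda$, and a map of $\A$ is
\emph{equivariant} if it commutes with $\lambda$. Two invariant states
$\psi,\psi'$ are \emph{conjugate} if $\psi'=\psi\circ\alpha$ for an
equivariant automorphism $\alpha$, that is, if the $C^*$-dynamical
systems $(\A,\lambda,\psi)$ and $(\A,\lambda,\psi')$ are isomorphic. The
\emph{mean entropy} of $\psi$ is
\[
s(\psi)=\lim_{L\to\infty}L^{-\nu}S(\psi|_{\Lambda_L}),\qquad
\Lambda_L=\{0,\dots,L-1\}^\nu,
\]
where $S$ is the von Neumann entropy.

Invariant pure states differ widely. The finitely correlated ones
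\cite{FNW92a,FNW94} are described by finitely many matrices. Bratteli,
Jorgensen, Kishimoto and Werner \cite{BJKW00} used the Cuntz algebra to
replace these matrices by operators in a factor, and gave a spectral
criterion for purity when the factor is of type I. The resulting pure
states are \emph{split}: the half chain generates a type I factor.
Critical ground states need not be split \cite{KMSW06}, and half-chain
factors of types $\mathrm{II}_\infty$ and $\mathrm{III}_\mu$,
$0<\mu\le1$, all occur \cite{LiYi26}. For $\nu\ge2$ there are also
states with topological order.

We show that for ground states conjugacy preserves only one of these
features, the mean entropy. Suppose that each of $\psi,\psi'$ is an
invariant pure state of one of the following kinds:
\begin{enumerate}
\item[(a)] the unique ground state of an invariant finite-range
interaction, with or without a spectral gap;
\item[(b)] a gapped ground state of such an interaction;
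\item[(c)] the only state vanishing on some family of positive local
elements;
\item[(d)] a split state, when $\nu=1$.
\end{enumerate}
Then, by Theorems \ref{ThmShield} and \ref{ThmMain},
\begin{equation}\label{eqMain}
\psi\text{ and }\psi'\text{ are conjugate}\iff s(\psi)=s(\psi').
\end{equation}
The automorphism can be chosen as a limit of products of time evolutions
of invariant finite-range interactions. If $s(\psi)=0$, it follows that
$\A$ contains a copy of $M_d$ on which $\psi$ is pure, and whose
translates commute and generate $\A$. Theorem \ref{ThmMain} also answers
the second question: the states conjugate to a pure product state
$\omega_0$ form a residual subset of the space of all invariant states.
The third question is answered by Theorem \ref{ThmEndo}: \emph{every}
invariant pure state equals $\omega_0\circ\alpha$ for some equivariant
endomorphism $\alpha$. These statements are analogues for pure states of
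the theorems of Ornstein \cite{Orn70} and Sinai \cite{Sin64}, but they
hold for the $C^*$-algebra itself and not just for a weak closure. We do
not know whether \eqref{eqMain} holds for all invariant pure states; see
Section \ref{Remarks}.

If the translations are ignored, all pure states of $\A$ lie in one
orbit. This is a theorem of Powers \cite{Pow67}, extended to other
algebras in \cite{BrKi00,KOS03}. Equivariant versions for on-site
actions of finite groups are in \cite{Oga21,MaSh26}. They use invariant
unitaries in the algebra, and for the translations there are none except
the scalars. Ground states joined by a gapped path of invariant
interactions are conjugate \cite{BMNS12}, and by \cite{Oga17} this
covers the finitely correlated pure states. That method stays within one
gapped phase. The density of the invariant pure states of the chain is
due to \cite{FNW92b}. The closest statements to \eqref{eqMain} that we
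know are in preprints of Mohari, who announces an isomorphism theorem
for Kolmogorov states of the chain \cite{Moh13} and considers the mean
entropy in this connection \cite{Moh17}. We have not verified those
arguments and do not use them.

As in \cite{KOS03}, the automorphism comes from an approximate
intertwining. The main task is to show that an invariant state close to
$\psi$, and of no smaller mean entropy, can be approximated by applying
to $\psi$ equivariant automorphisms close to the identity. In Section
\ref{Shield} we show that $\psi$ is concentrated, in a large cube, on a
subspace resembling an error-correcting code. In Section \ref{Inter} we
map one such subspace onto another by an operator which almost commutes
with each of the individual spins. The argument there is adapted from
quantum query complexity \cite{LMRSS11}. In Section \ref{Markers} we
pass from operators in a cube to equivariant automorphisms, by a quantum
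version of the marker method of ergodic theory. Section \ref{Conj}
combines these steps.

For background on quantum spin systems see \cite{BrRoII,Isr79}.

\section{Equivariant maps and mean entropy}\label{Prelim}

For $X\subset\Z^\nu$ let $\A_X$ be the subalgebra belonging to $X$, and
put $\A_0=\A_{\{0\}}$. If $X$ is finite, then
$\A_X=\mathcal B(\cH_X)$ with $\cH_X=(\mathbb C^d)^{\otimes X}$, and the
elements of $\A_X$ are called local. We write $|z|$ for the maximum norm
on $\Z^\nu$ and $\tr$ for the tracial state. For $k\in\A$ put
\[
\partial_y(k)=\sup\{\|[k,a]\| : a\in\A_{\{y\}},\ \|a\|\le1\},\qquad
\partial(k)=\sup_y\partial_y(k).
\]

The set $\cS$ of invariant states is compact and metrizable in the
weak$^*$ topology. The mean entropy is affine and upper semicontinuous,
and it is the infimum of the numbers $L^{-\nu}S(\psi|_{\Lambda_L})$
\cite[Section 6.2.4]{BrRoII}. Thus $s(\psi)<\log d$ unless $\psi=\tr$,
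and the sets $\cS_t=\{\psi\in\cS: s(\psi)\ge t\}$ are compact.

\begin{lemma}\label{LemEnt}
If $\alpha$ is an equivariant unital endomorphism and $\psi\in\cS$, then
$s(\psi\circ\alpha)\ge s(\psi)$. In particular, conjugate states have
the same mean entropy.
\end{lemma}

\begin{proof}
The pressure
\[
\Pi(h)=\lim_{L\to\infty}L^{-\nu}\log\tr\exp\Bigl(-\sum_{x\in\Lambda_L}\lambda_x(h)\Bigr)
\]
exists for local $h=h^*$. The terms of the sequence are $1$-Lipschitz in
$h$, so it exists for all $h=h^*\in\A$. By the variational principle
\cite[Chapter II]{Isr79},
$s(\psi)=\log d+\inf_h(\Pi(h)+\psi(h))$. Uniqueness of the trace gives
$\Pi(\alpha(h))=\Pi(h)$. Hence $s(\psi\circ\alpha)$ is the same infimum,
taken over $\alpha(\A)$ only.
\end{proof}

\begin{lemma}\label{LemSM}
Let $\psi\in\cS$ be pure, let $s'>s(\psi)$, and let
$P_L\in\A_{\Lambda_L}$ be projections. There are projections
$P'_L\le P_L$ in $\A_{\Lambda_L}$, of rank at most $e^{s'L^\nu}$, with
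$\psi(P_L-P_L')\to0$.
\end{lemma}

\begin{proof}
The state $\psi$ is ergodic. The quantum Shannon--McMillan theorem
\cite{BKSS04} therefore gives projections $Q_L\in\A_{\Lambda_L}$ of rank
at most $e^{s'L^\nu}$ with $\psi(Q_L)\to1$. Let $P_L'$ be the range
projection of $P_LQ_L$. Then $(P_L-P_L')Q_L=0$.
\end{proof}

For an equivariant automorphism $\alpha$ define
\[
|\alpha|=\sup\{\|\alpha(a)-a\| : a\in\A_0,\ \|a\|\le1\}.
\]
Then $|\alpha^{-1}|=|\alpha|\le2$ and
$|\alpha\beta|\le|\alpha|+|\beta|$. Since the translates of $\A_0$
generate $\A$, we have $\alpha(a)\to a$ for every $a\in\A$ as
$|\alpha|\to0$. A local element $h=h^*$ defines a derivation
$\delta_h(a)=i\sum_x[\lambda_x(h),a]$ on the local elements. It
generates a group $e^{t\delta_h}$ of equivariant automorphisms, which is
the limit of the finite-volume evolutions
\cite[Theorem 6.2.4]{BrRoII}, and
\[
|e^{t\delta_h}|\le|t|\,\|\delta_h|_{\A_0}\|.
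\]
Let $\cG_0$ be the group generated by all the $e^{t\delta_h}$, and put
\[
Z_\eps(\psi)=\text{the weak$^*$ closure of }
\{\psi\circ\beta:\beta\in\cG_0,\ |\beta|\le\eps\}.
\]
If $\varphi\in Z_\eps(\psi)$, then
$Z_{\eps'}(\varphi)\subset Z_{\eps+\eps'}(\psi)$.

\section{Ground states, split states and shielded states}\label{Shield}

In this section we isolate the property of the states (a)--(d) which is
used in the rest of the paper.

Let $\emptyset\neq G\subset\Z^\nu$. A \emph{query on} $G$ is an element
of $\A\otimes M_k$, for any $k$, of the form
$\sum_{x\in G}\lambda_x(a)\otimes q_x$. Here $a$ is a contraction in
$\A_0$ and the $q_x$ are mutually orthogonal projections in $M_k$. An
\emph{$m$-test on} $G$ is a product
\[
X=Y_0O_1Y_1\cdots O_mY_m
\]
of queries $O_i$ on $G$ and contractions $Y_i\in\one\otimes M_k$. Tests
are contractions, and since $\one$ is a query, shorter products are
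$m$-tests too. For a state $\psi$ we write $\psi(X)\in M_k$ for
$(\psi\otimes\operatorname{id})(X)$, and for an operator $V$ we write
$V$ for $V\otimes\one$.

An invariant pure state $\psi$ is \emph{shielded} if, for large $L$,
there are sets $G_L\subset\Lambda_L$ and projections
$P_L\in\A_{\Lambda_L}$ such that $|G_L|/L^\nu\to1$, $\psi(P_L)\to1$, and
for each $m$
\begin{equation}\label{eqShield}
\sup\{\|P_LXP_L-P_L\otimes\psi(X)\| : X\text{ an $m$-test on }G_L\}\longrightarrow0 .
\end{equation}
This is a strengthened form of the approximate error detection
condition for the subspace $P_L\cH_{\Lambda_L}$; compare \cite{KnLa97}.

Let $\A^\infty$ be the dense $*$-algebra of those $b\in\A$ for which
$\dist(b,\A_{[-R,R]^\nu})$ decreases faster than every power of $R$. Let
$\mathfrak L_\psi=\{b:\psi(b^*b)=0\}$ be the left kernel of $\psi$. We
call $\psi\in\cS$ \emph{locally determined} if it is the only state of
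$\A$ whose left kernel contains $\mathfrak L_\psi\cap\A^\infty$.

\begin{theorem}\label{ThmShield}
\leavevmode
\begin{enumerate}
\item Invariant states of the kinds \textup{(a)}, \textup{(b)} and
\textup{(c)} in Section \textup{\ref{Intro}} are locally determined. If
$\psi$ is locally determined, so is $\psi\circ\beta$ for
$\beta\in\cG_0$.
\item Locally determined states are shielded.
\item If $\nu=1$, every invariant pure split state is shielded and has
mean entropy zero.
\end{enumerate}
\end{theorem}

\begin{remark}
Ground states are understood in the sense of
\cite[Definition 5.3.18]{BrRoII}, and uniqueness in (a) means uniqueness
among all ground states. In (b) a ground state is called gapped if $0$
is a simple isolated eigenvalue of its GNS Hamiltonian. The interaction
may then have other ground states.
\end{remark}

To prove the theorem we need a norm adapted to tests. For
$F\colon G^m\to\mathcal B(\cK)$ let
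\[
\|F\|_G=\sup\Bigl\|\sum_{x\in G^m}F(x)\otimes
Y_0q_{1,x_1}Y_1\cdots q_{m,x_m}Y_m\Bigr\|.
\]
The supremum is over all $k$, all contractions $Y_i\in M_k$, and all
families $(q_{i,x})_{x\in G}$ of mutually orthogonal projections in
$M_k$. We abbreviate
\[
[a_1,\dots,a_m]_x=\lambda_{x_1}(a_1)\cdots\lambda_{x_m}(a_m).
\]

\begin{lemma}\label{LemNorm}
\leavevmode
\begin{enumerate}
\item If $F$ is the product of a characteristic function of $x_i$ and a
function $F'$ of the other variables, then $\|F\|_G\le\|F'\|_G$.
\item For $i\ne j$, multiplication by the characteristic function of
$\{x_i-x_j=z\}$ does not increase $\|F\|_G$.
\item If $F$ is scalar valued, reversing the order of the variables
preserves $\|F\|_G$.
\item Let $V,V'$ map $\cK$ into a representation space of $\A$, and let
$F(x)=V^*[a_1,\dots,a_m]_xV'$. Then
$\|F\|_G\le\|V\|\|a_1\|\cdots\|a_m\|\|V'\|$. In this bound one may
replace $\|V\|\|a_1\|$ by $\sup_{y\in G}\|\lambda_y(a_1^*)V\|$, or
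$\|a_m\|\|V'\|$ by $\sup_{y\in G}\|\lambda_y(a_m)V'\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the sum over $x_i$ yields a projection, which is absorbed into
the $Y$'s. For (2), let $\theta(y)$, $y\in\Z^\nu$, be independent
uniformly distributed phases. The characteristic function is the mean of
$\theta(x_i)\overline{\theta(x_j+z)}$, and each phase is absorbed into
the $Y$'s by means of a contraction such as $\sum_y\theta(y)q_{i,y}$.
For (3), transpose the matrices. In (4) the sum is a product of the
$Y$'s and of operators of the form $\sum_yA_y\otimes q_y$, and such an
operator has norm at most $\sup_y\|A_y\|$.
\end{proof}

We also use two facts on left ideals \cite[2.9.1 and 2.9.5]{Dix77}. The
kernel of a pure state $\psi$ is $\mathfrak L_\psi+\mathfrak L_\psi^*$,
and a closed left ideal is the intersection of the left kernels of pure
states which contain it.

\begin{proof}[Proof of Theorem \textup{\ref{ThmShield}}]
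(1) Let $\sigma$ be the evolution of an invariant finite-range
interaction. By the Lieb--Robinson bound \cite{NSY19} there are
$C,v,\mu>0$ such that
\[
\dist\bigl(\sigma_t(a),\A_{[-R-R',R+R']^\nu}\bigr)
\le C(R+1)^\nu e^{v|t|-\mu R'}\|a\|,\qquad a\in\A_{[-R,R]^\nu}.
\]
Hence $\sigma_t(\A^\infty)=\A^\infty$, which proves the assertion about
$\cG_0$. It also follows that
$\sigma_f(a)=\int f(t)\sigma_t(a)\,dt$ lies in $\A^\infty$ if $a$ is
local and $f$ is a Schwartz function. Put
$\hat f(E)=\int f(t)e^{itE}dt$. A state is a ground state if and only if
its left kernel contains all such $\sigma_f(a)$ with
$\hat f\in C_c^\infty(-\infty,0)$ \cite[Proposition 5.3.19]{BrRoII}.
This settles (a).

In case (b), let $\rho$ be a state whose left kernel contains
$\mathfrak L_\psi\cap\A^\infty$. Then $\rho$ is a ground state, so it is
$\sigma$-invariant. If $\hat f(0)=1$ and $\hat f$ is supported in a
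small neighbourhood of $0$, the gap gives
$\sigma_f(a)-\psi(a)\one\in\mathfrak L_\psi$. Thus
$\rho(a)=\rho(\sigma_f(a))=\psi(a)$. In case (c), take square roots of
the given positive elements.

(2) The closure of $\mathfrak L_\psi\cap\A^\infty$ is a proper closed
left ideal which lies in the left kernel of no state but $\psi$. So
$\psi$ is pure, and there is a sequence $b_j\in\A^\infty$ which is dense
in $\mathfrak L_\psi$. Let $B_L$ be the lattice cube
$[-\sqrt L,\sqrt L]^\nu$, let $G_L=\{x:x+B_L\subset\Lambda_L\}$, and let
$b_{j,L}$ be a nearest point to $b_j$ in $\A_{B_L}$. Choose
$J_L\to\infty$ so slowly that
$\sum_{j\le J_L}\|b_j-b_{j,L}\|^2\le L^{-6\nu}$. Then
\[
K_L=\sum_{j\le J_L}\sum_{y\in G_L}\lambda_y(b_{j,L}^*b_{j,L})\in\A_{\Lambda_L}
\]
satisfies $\psi(K_L)\le L^{-5\nu}$. Its spectral projection $P_L$ for
$[0,L^{-4\nu}]$ has $\psi(P_L)\ge1-L^{-\nu}$, and
\begin{equation}\label{eqKill}
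\|\lambda_y(b_j)P_L\|\le2L^{-2\nu}\qquad(y\in G_L,\ j\le J_L).
\end{equation}

For $a_1,\dots,a_m\in\A$ put
\[
F_L(x)=P_L[a_1,\dots,a_m]_xP_L-\psi([a_1,\dots,a_m]_x)P_L .
\]
We show by induction on $m$ that $\|F_L\|_{G_L}\to0$. Since $\A_0$ is
finite-dimensional, this implies \eqref{eqShield}. The case $m=0$ is
trivial. By Lemma \ref{LemNorm}(4), $\|F_L\|_{G_L}\le2\prod\|a_i\|$. We
may therefore assume that $a_2,\dots,a_m$ are local and that $a_1$ is
one of $\one$, $b_j^*$, $b_j$. The first case follows from the induction
hypothesis and Lemma \ref{LemNorm}(1). The second follows from
\eqref{eqKill} and Lemma \ref{LemNorm}(4). In the third case we commute
$\lambda_{x_1}(b_j)$ to the right end of the product. The resulting
product is annihilated by $\psi$. On summing over the values of $x_1$,
parts (1) and (4) of the lemma bound its contribution by
$2L^{-\nu}\prod_{i\ge2}\|a_i\|$. The commutator terms are indexed by
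$i\ge2$ and $z\in\Z^\nu$. Each is the characteristic function of
$\{x_1-x_i=z\}$ times the function $F_L$ of $m-1$ variables which
belongs to $a_2,\dots,a_m$, with $a_i$ replaced by the commutator
$[\lambda_z(b_j),a_i]$. Each tends to zero by induction and Lemma
\ref{LemNorm}. Their sum does too, because
$\sum_z\|[\lambda_z(b_j),a_i]\|<\infty$.

(3) We work in the GNS representation $(\cH,\Psi)$. By the split
property and irreducibility,
$\cH=\cH_-\otimes\cH_{\Lambda_L}\otimes\cH_+$, where
$\A_{(-\infty,-1]}''=\mathcal B(\cH_-)$ and
$\A_{[L,\infty)}''=\mathcal B(\cH_+)$. Fix $\delta>0$. Choose finitely
many orthonormal eigenvectors $e_i$ of the density matrix of $\psi$ on
$\cH_-$, with eigenvalues $\mu_i>0$ of sum at least $1-\delta$. Choose
$f_j$, $\mu'_j$ in the same way for $\cH_+$, the choices for different
$L$ being related by translation. Put
\[
\xi_{ij}=(\mu_i\mu_j')^{-1/2}(e_i^*\otimes\one\otimes f_j^*)\Psi\in\cH_{\Lambda_L},
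\]
and let $P_L$ project onto the span of these vectors. Then
$\psi(P_L)\ge1-2\delta$, and the rank of $P_L$ is bounded. Hence
$s(\psi)\le2\delta\log d$, and so $s(\psi)=0$.

For fixed $y\in\mathcal B(\cH)$ we have $\psi(yc)-\psi(y)\psi(c)\to0$ as
$R\to\infty$, uniformly over contractions
$c\in\A_{\Z\setminus[-R,R]}''$, because weak limit points of such $c$
are scalars. Apply this to $y=e_ie_k^*$ and, after a translation, to
$y=f_jf_l^*$. With $G_L=[\sqrt L,L-\sqrt L]$ we get
\[
\langle\xi_{ij},a\xi_{kl}\rangle-\delta_{ik}\delta_{jl}\psi(a)\longrightarrow0
\]
uniformly over contractions $a\in\A_{G_L}$. So the map
$a\mapsto P_LaP_L-\psi(a)P_L$ on $\A_{G_L}$ tends to zero in norm. Its
values are matrices of bounded size, so it tends to zero in completely
bounded norm, and \eqref{eqShield} holds. Finally let $\delta$ tend to
zero slowly with $L$.
\end{proof}

\section{Approximate intertwiners}\label{Inter}

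The aim of this section is to show that two subspaces which no test can
distinguish are related by an operator almost commuting with each spin.
The point is that the constants do not depend on the volume. The proof
adapts the conversion of a solution of the adversary semidefinite
program into a query algorithm, with the effective spectral gap lemma,
from \cite{LMRSS11}.

\begin{theorem}\label{ThmInter}
For every $\eps>0$ there are $m\in\mathbb N$ and $\eps_1>0$ with the
following property. Let $G\subset\Lambda$ be finite sets and
$V_0,V_1\colon\cK\to\cH_\Lambda$ isometries such that
\[
\|V_0^*XV_0-V_1^*XV_1\|\le\eps_1\quad\text{for all $m$-tests $X$ on }G.
\]
Then there is a contraction $T\in\A_\Lambda$ with $TV_0=V_1$ and
$\partial_y(T)\le\eps$ for all $y\in G$.
\end{theorem}

\begin{proof}
Fix a basis of $M_d$ consisting of $d^2$ unitaries orthonormal for
$\tr$, and let $(u_i)$ list their translates to the sites of $G$. Let
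$0<\mu<1$. We first show that, for suitable $m$ and $\eps_1$ depending
on $\mu$, there is a contraction $T_0$ with
\begin{equation}\label{eqT0}
\Real V_1^*T_0V_0\ge1-\mu,\qquad\|T_0-u_i^*T_0u_i\|\le\mu\quad\text{for all }i.
\end{equation}

Suppose there is none. By the minimax theorem there are $\rho\ge0$ on
$\cK$ and $Z_i\in\A_\Lambda$, with $\Tr\rho+\sum\|Z_i\|_1\le1$, such
that
\[
\Tr\rho(\one-\Real V_1^*T_0V_0)+\sum_i\Real\Tr Z_i(T_0-u_i^*T_0u_i)>\mu
\]
for all contractions $T_0$. Taking $T_0=0$ shows that $\Tr\rho>\mu$.
After division by $\Tr\rho$ we have $\Tr\rho=1$,
$\sum\|Z_i\|_1\le1/\mu$, and
\[
\|\Delta\|_1\le1-\mu,\quad\text{where}\quad
\Delta=V_0\rho V_1^*-\sum_i(Z_i-u_iZ_iu_i^*).
\]
Factor $\Delta=\zeta_0\zeta_1^*$ and $Z_i=\xi_i\chi_i^*$ so that, in
Hilbert--Schmidt norm,
\[
\|\zeta_0\|^2=\|\zeta_1\|^2\le1-\mu,\qquad
\sum\|\xi_i\|^2\le\mu/8,\qquad\sum\|\chi_i\|^2\le8\mu^{-3}.
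\]
Write $\xi=(\xi_i)$, $\chi=(\chi_i)$ and $O\xi=(u_i\xi_i)$, and form the
rows
\[
\Theta_0=(V_0\rho^{1/2},\zeta_0,\xi,O\xi),\qquad
\Theta_1=(V_1\rho^{1/2},-\zeta_1,-\chi,O\chi).
\]
Rows of this shape form a Hilbert space
$\cH_\Lambda\otimes\mathbb C^k$, on which $\A_\Lambda$ acts by left
multiplication and $M_k$ by right multiplication. The definition of
$\Delta$ says that $\Theta_0\Theta_1^*=0$. Hence there is a projection
$E\in\one\otimes M_k$ with $E\Theta_0=\Theta_0$ and $E\Theta_1=0$.

Let
\[
\Gamma=\one\oplus\one\oplus\frac12\begin{pmatrix}\one&O^*\\O&\one\end{pmatrix},
\qquad A=\Gamma E\Gamma .
\]
The projection $\Gamma$ is a sum of $1+2d^2$ $1$-tests, so $A^{2n}$ is a
sum of $(1+2d^2)^{4n}$ $4n$-tests on $G$. We have $A\Theta_0=\Theta_0$
and $\Gamma\Theta_1=(V_1\rho^{1/2},-\zeta_1,0,0)$. Since
$\Gamma\Theta_1=\Gamma(\one-E)\Theta_1$,
\[
\|A^n\Gamma\Theta_1\|^2\le\|A^{2n}(\one-A)\|\,\|\Theta_1\|^2
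\le\frac{2+16\mu^{-3}}{2n}.
\]
Put $\Omega_j=(V_j\rho^{1/2},0,0,0)$ for $j=0,1$. From
$\langle\Theta_0,A^n\Omega_0\rangle=1$ we get
\[
\|A^n\Omega_0\|^2\ge\|\Theta_0\|^{-2}\ge(2-3\mu/4)^{-1}\ge\tfrac12+\tfrac{3\mu}{16}.
\]
On the other hand
$\|\Omega_1-\frac12\Gamma\Theta_1\|^2\le\frac12$. So
$\|A^n\Omega_1\|^2\le\frac12+\frac\mu{16}$ for some $n$ depending only
on $\mu$. The vectors $\Omega_0,\Omega_1$ are the images of one unit
vector under $V_0,V_1$. Thus
$\|V_0^*A^{2n}V_0-V_1^*A^{2n}V_1\|\ge\mu/8$. This is impossible if
$m=4n$ and $\eps_1<\frac\mu8(1+2d^2)^{-4n}$, which proves \eqref{eqT0}.

By \eqref{eqT0}, both $\|T_0V_0-V_1\|$ and $\|T_0^*V_1-V_0\|$ are at
most $\sqrt{2\mu}$. The contraction
\[
T=V_1V_0^*+(\one-V_1V_1^*)T_0(\one-V_0V_0^*)
\]
therefore satisfies $TV_0=V_1$ and $\|T-T_0\|\le2\sqrt{2\mu}$. Expanding
in the unitary basis gives $\partial_y(T)\le d(\mu+4\sqrt{2\mu})$ for
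$y\in G$. It remains to take $\mu$ small.
\end{proof}

The next two results will be used to verify the hypothesis of Theorem
\ref{ThmInter}. The first depends on purity. For a product state it is
related to the lower bound for quantum search in \cite{BBBV97}.

\begin{proposition}\label{ProCont}
Let $\omega\in\cS$ be pure, $m\in\mathbb N$ and $\eps>0$. There are a
finite set $B_0\subset\Z^\nu$ and $\delta_0>0$ with the following
property. If $\rho$ is any state and
\[
\|(\rho\circ\lambda_y-\omega)|_{\A_{B_0}}\|<\delta_0\quad\text{for all }y\in G,
\]
then $\|\rho(X)-\omega(X)\|\le\eps$ for all $m$-tests $X$ on $G$.
\end{proposition}

\begin{proof}
Let $\rho_n$ be states and $G_n$ sets such that
$\sup_{y\in G_n}|\rho_n(\lambda_y(a))-\omega(a)|\to0$ for all $a$. For
local $a_1,\dots,a_m$ and a permutation $\pi$, put
\[
F_n^\pi(x_1,\dots,x_m)=(\rho_n-\omega)\bigl(\lambda_{x_{\pi(1)}}(a_{\pi(1)})
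\cdots\lambda_{x_{\pi(m)}}(a_{\pi(m)})\bigr).
\]
It suffices to prove that $\|F^\pi_n\|_{G_n}\to0$. We use induction on
$m$, the case $m=0$ being trivial.

Exchanging two adjacent factors changes $F_n^\pi$ by a finite sum of
commutator terms. Each of these is the characteristic function of some
$\{x_i-x_j=z\}$ times a function of the same kind in the $m-1$ variables
other than $x_i$. By induction and Lemma \ref{LemNorm}, it follows that
$\limsup_n\|F_n^\pi\|_{G_n}$ does not depend on $\pi$. With
$a_2,\dots,a_m$ fixed contractions, denote it by $N(a_1)$. Then $N$ is a
seminorm on the local elements, $N(a)\le2\|a\|$, and $N(\one)=0$ by
induction. Taking the identity permutation, Lemma \ref{LemNorm}(4) gives
$N(c^*)\le2\omega(c^*c)^{1/2}$. Taking the order-reversing permutation,
parts (3) and (4) give $N(b)\le2\omega(b^*b)^{1/2}$. So the continuous
extension of $N$ vanishes on
$\mathbb C\one+\mathfrak L_\omega+\mathfrak L_\omega^*=\A$.
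\end{proof}

\begin{lemma}\label{LemCode}
There is a constant $C$ with the following property. Let $\rho$ be a
density matrix, let $a_1,\dots,a_K$ be contractions on the same space,
and let $D\in\mathbb N$ and $0<t<1$. If $C(D+\log K)\|\rho\|\le t^2$,
there is an isometry $V$ from $\mathbb C^D$ into the range of $\rho$
with $\|V^*a_iV-\Tr(\rho a_i)\one\|\le t$ for all $i$.
\end{lemma}

\begin{proof}
This is the usual random subspace argument. Let
$V'=\rho^{1/2}\gamma$, where the matrix $\gamma$ has $D$ columns and
independent standard complex Gaussian entries. Let $a$ be a selfadjoint
contraction and $\xi$ a unit vector. Then $\langle V'\xi,aV'\xi\rangle$
is distributed as $\sum\mu_jE_j$, where the $E_j$ are independent
exponential variables of mean $1$ and the $\mu_j$ are the eigenvalues of
$\rho^{1/2}a\rho^{1/2}$. We have $\sum\mu_j=\Tr\rho a$, and both
$\max|\mu_j|$ and $\sum\mu_j^2$ are at most $\|\rho\|$. By Bernstein's
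inequality \cite[Theorem 2.8.2]{Ver18}, a deviation of more than $t/40$
from the mean has probability at most $2e^{-ct^2/\|\rho\|}$, with $c>0$
universal. Let $\xi$ run through a $\frac14$-net of the sphere with at
most $9^{2D}$ points, and let $a$ run through $\one$ and the real and
imaginary parts of the $a_i$. If $C$ is large, we obtain $V'$ with
$\|V'^*aV'-\Tr(\rho a)\one\|\le t/20$ for all these $a$. Take
$V=V'(V'^*V')^{-1/2}$.
\end{proof}

\section{From local unitaries to equivariant automorphisms}\label{Markers}

Applying one unitary in every cube of a tiling gives a periodic
automorphism. In this section we imitate the averaged effect of this
automorphism by an equivariant one of comparable size.

\begin{theorem}\label{ThmImpl}
Let $\psi\in\cS$ be pure, let $B$ be finite, and let $\eps,\eta>0$. For
all sufficiently large $l$ the following holds. If
$h=h^*\in\A_{\Lambda_l}$, $\|h\|\le\pi$ and $\partial(h)\le\eps$, then
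there is $\rho\in Z_{2^{\nu+2}\eps}(\psi)$ with
\[
\Bigl|\rho(a)-l^{-\nu}\sum_{y\in\Lambda_l}\psi\bigl(e^{ih}\lambda_y(a)e^{-ih}\bigr)\Bigr|
\le\eta\|a\|,\qquad a\in\A_B.
\]
\end{theorem}

We first write a sparse periodic pattern into the state, and then let
this pattern determine where $h$ acts. From now on a subscript $x$ or
$x'$ on an operator denotes its translate: $k_x=\lambda_x(k)$.

Let $j\ge3$ and $L=j^2l$. Divide $\Lambda_L$ into the \emph{cells}
$lt+\Lambda_l$, $t\in\Lambda_{j^2}$. Let $\Sigma$ be the union of the
cells with $t\in J^\nu$, where
\[
J=\{0,1,\dots,j-1\}\cup\{j,2j,\dots,(j-1)j\}.
\]
Then $|\Sigma|\le(2/j)^\nu L^\nu$. Since $J-J$ contains all integers of
modulus at most $j^2-j$, and $J$ contains $0$ and $j^2-j$, we have:
\begin{gather}
|\Sigma\cap(\Sigma+z)|\ge(l/2)^\nu\quad\text{if }|z|\le L/2;\label{eqNear}\\
(S+z)\cap\Lambda_L=\emptyset\text{ for some cell }S\subset\Sigma
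\quad\text{if }|z|>L/2.\label{eqFar}
\end{gather}
Fix a basis of $\mathbb C^d$ labelled by $0,\dots,d-1$, a function
$w\colon\Sigma\to\{0,1\}$, and an integer $n\ge1$. For $S\subset\Sigma$
let $N_S\in\A_S$ be the diagonal operator which counts the sites of $S$
where the configuration differs from $w$. Let $p^S$ and $r^S$ be its
spectral projections for $\{0\}$ and $[0,n]$, and put
\[
p=p^\Sigma,\qquad r=r^\Sigma,\qquad g=(\one-N_\Sigma/n)_+ .
\]
Then $p\le g\le r$ and $\partial(g)\le2/n$. If $a$ acts on at most $n$
sites, then $ap^S=r^Sap^S$. If $a$ acts on one site, then $ag=rag$.

\begin{lemma}\label{LemMarker}
Let $j$, $n$ and finitely many invariant states $\rho$ be given. For all
large $l$ there is a function $w$, called a \emph{marker}, such that
\begin{enumerate}
\item $r_xr_{x'}=0$ whenever $0<|x-x'|\le L/2$;
\item $\rho(r^S)\le L^{-8\nu}$ for each given $\rho$ and each cell
$S\subset\Sigma$.
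\end{enumerate}
\end{lemma}

\begin{proof}
Choose $w$ uniformly at random. For fixed $z\ne0$ the events
$w(y)\ne w(y-z)$, $y\in\Sigma\cap(\Sigma+z)$, are independent and have
probability $\frac12$. If more than $2n$ of them occur, then
$r\lambda_z(r)=0$. By \eqref{eqNear}, for $|z|\le L/2$ this fails with
probability exponentially small in $l^\nu$. The mean of $\rho(r^S)$ is
exponentially small as well, since a given configuration on $S$ is
exponentially unlikely to lie within distance $n$ of $w|_S$. There are
only polynomially many conditions.
\end{proof}

Let $I\subset\Z^\nu$ have diameter at most $L/2$, and let $A(x)$,
$x\in I$, be operators. Property (1) gives
\begin{equation}\label{eqOrth}
\begin{aligned}
\Bigl\|\sum_{x\in I}A(x)\Bigr\|^2&\le\sum_{x\in I}\|A(x)\|^2
&&\text{if }A(x)=r_xA(x),\\
\Bigl\|\sum_{x\in I}A(x)\Bigr\|&=\max_{x\in I}\|A(x)\|
&&\text{if }A(x)=r_xA(x)r_x.
\end{aligned}
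\end{equation}

Extend $w$ periodically to $\Sigma_*=\Sigma+L\Z^\nu$. Let
$E\colon\A\to\A_{\Z^\nu\setminus\Sigma_*}$ be the slice map given by the
pure product state $w$ on $\Sigma_*$. The \emph{marked state} is
\[
\psi^w=L^{-\nu}\sum_{y\in\Lambda_L}\psi\circ E\circ\lambda_y\in\cS .
\]

\begin{lemma}\label{LemWrite}
Let $\psi\in\cS$ be pure and $\eta>0$. If $j$ is sufficiently large,
then for every $l$ and every $w$ with $\psi(p)\le L^{-8\nu}$, the set
$Z_\eta(\psi)$ contains a state at norm distance at most $\eta$ from
$\psi^w$.
\end{lemma}

\begin{proof}
In this proof $C$ denotes constants depending only on $\nu$. Let
$0<\theta\le t<\frac12$ with $1/\theta\in\mathbb N$. These numbers will
be chosen at the end, in terms of $\eta$. Fix $s'$ with
$s(\psi)<s'<\log d$, and take $j$ so large that $\kappa=(2/j)^\nu$
satisfies
\begin{equation}\label{eqRoom}
3\kappa\log d\le(\log d-s')\theta^\nu .
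\end{equation}
In particular $\kappa\le\theta$. The projection
$q=\bigvee_{x\in\Lambda_L}p_x$ has $\psi^w(q)=1$ and
$\psi(q)\le L^{-7\nu}<\theta^2$.

Fix a finite set $B$. By Lemma \ref{LemMarker} choose a second marker
$\hat w$ for the two states $\psi,\psi^w$, with the same $j$ and with
$\hat n\ge|B|$. Its data carry hats, and $\hat l$ tends to infinity
through multiples of $2L/\theta$. Put $\Lambda=\Lambda_{\hat L}$,
$N=|\Lambda|$, $\Lambda'=\Lambda_{\theta\hat L}$ and
\[
\Xi=\Lambda'\cup\hat\Sigma\cup(\Sigma_*\cap\Lambda),
\qquad\text{so that }|\Xi|\le3\theta N .
\]
By Lemma \ref{LemSM}, for large $\hat l$ there is a projection
$Q\le\one-q$ in $\A_{\Lambda'}$, of rank at most $e^{s'|\Lambda'|}$,
with $\psi(Q)\ge1-\theta^2$. By \eqref{eqRoom}, its rank in $\A_\Xi$ is
at most
\[
e^{s'|\Lambda'|}d^{2\kappa N}\le d^{|\Lambda'|-\kappa N}
\le d^{|\Lambda'\setminus\hat\Sigma|}.
\]
So there is $v\in\A_\Xi$ with $v^*v=Q$, whose range lies in the span of
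the configurations equal to $\hat w$ on $\hat\Sigma$ and to $w$ on
$\Xi\setminus(\Lambda'\cup\hat\Sigma)$. In particular $v=\hat pv$. Let
$\delta$ be the derivation defined by $N^{-1/2}(v+v^*)$, and let
$\beta=e^{t\delta}$.

If $a\in\A_0$, then $[v_x,a]=\hat r_x[v_x,a]$, and this vanishes unless
$x\in-\Xi$. Splitting $-\Lambda$ into $2^\nu$ cubes and using
\eqref{eqOrth}, we find
\begin{equation}\label{eqCost}
|\beta|\le Ct(|\Xi|/N)^{1/2}\le Ct\theta^{1/2}.
\end{equation}

Next let $a$ be a contraction in $\A_B$. Tile $\Z^\nu$ by cubes $I$ of
side $\hat L/2$. By \eqref{eqOrth}, $N^{-1/2}\sum_{x\in I}v_x$ has norm
at most $1$, and it is supported in a cube of side $2\hat L$. Hence
$\|\delta^3(a)\|\le C$ for large $\hat l$, and
\begin{equation}\label{eqTaylor}
\|\beta(a)-a-t\delta(a)-\tfrac12t^2\delta^2(a)\|\le Ct^3 .
\end{equation}
Both $\delta(a)$ and $\delta^2(a)$ are combinations, with coefficients
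of modulus at most $1$, of $O(N^2)$ monomials. Each monomial $A$ is a
product in some order of $a$ and one or two \emph{letters} $v_x$ or
$v_x^*$. For $\rho=\psi$ or $\psi^w$ we claim that
$|\rho(A)|\le N^{-4}$, unless the letters are $v_x^*,v_x$, in this order
and with the same $x$.
\begin{itemize}
\item If the first letter is $v_x$, then $A=\hat r_xA$, and Lemma
\ref{LemMarker}(2) applies. The case where the last letter is $v_x^*$ is
symmetric.
\item If the letters are $v_{x'}^*,v_x$ with $0<|x-x'|\le\hat L/2$, then
$A=0$ by Lemma \ref{LemMarker}(1).
\item If the letters are $v_{x'}^*,v_x$ with $|x-x'|>\hat L/2$, choose
by \eqref{eqFar} a cell $S\subset\hat\Sigma$ with $S+x'$ disjoint from
$\Lambda+x$. Since $v^*=v^*\hat p^S$, we have $A=A\hat r^S_{x'}$, and
Lemma \ref{LemMarker}(2) applies again.
\end{itemize}
This proves the claim. As $\hat l\to\infty$ we therefore have
$\rho(\delta(a))\to0$ and
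\begin{equation}\label{eqSecond}
\tfrac12\rho(\delta^2(a))=
\frac1N\sum_x\rho\bigl(v_x^*av_x-\tfrac12Q_xa-\tfrac12aQ_x\bigr)+o(1).
\end{equation}
The sum is over the $N+o(N)$ points $x$ for which $\Lambda+x$ meets $B$.

For $\rho=\psi^w$ the sum vanishes, because $\psi^w(Q)=0$. For all but
$2\theta N+o(N)$ of the points $x$, the set $B-x$ lies in
$\Lambda\setminus(\Lambda'\cup\hat\Sigma)$, and then
$v^*\lambda_{-x}(a)v=Q\,E(\lambda_{-x}(a))$. Since
$\psi(Q)\ge1-\theta^2$, the value of \eqref{eqSecond} for $\rho=\psi$ is
within $C\theta+o(1)$ of $\psi^w(a)-\psi(a)$. Put
$\rho_u=u\psi+(1-u)\psi^w$ for $0\le u\le1$. By \eqref{eqTaylor}, for
large $\hat l$,
\[
\|(\rho_u\circ\beta-\rho_{(1-t^2)u})|_{\A_B}\|\le Ct^3 .
\]

Now suppose that $\rho\in Z_\eps(\psi)$ and $\|\rho-\rho_u\|\le e$. Let
$B$ increase to $\Z^\nu$ and take a weak$^*$ limit point $\rho'$ of the
corresponding states $\rho\circ\beta$. By \eqref{eqCost},
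\[
\rho'\in Z_{\eps+Ct\theta^{1/2}}(\psi),\qquad
\|\rho'-\rho_{(1-t^2)u}\|\le e+Ct^3 .
\]
Start from $\rho_1=\psi$ and repeat this
$k=\lceil t^{-2}\log(1/t)\rceil$ times. As $(1-t^2)^k\le t$, we reach a
state in $Z_{Ckt\theta^{1/2}}(\psi)$ within $Ckt^3+2t$ of $\psi^w$.
Choose first $t$ and then $\theta$ so that both quantities are at most
$\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{ThmImpl}}]
Choose $j$ as in Lemma \ref{LemWrite} for $\min(\eps,\eta/3)$, and so
that $2(2/j)^\nu\le\eta/3$. Choose $n\ge2\pi j^{2\nu}/\eps$. For large
$l$, let $w$ be a marker for $\psi$. Let $H$ be the sum of the
translates of $h$ to the cells of $\Lambda_L$ outside $\Sigma$, and put
$k=gH=Hg$. Then
\[
\partial(k)\le\eps+2\|H\|/n\le2\eps .
\]
For $a\in\A_0$ we have $[k_x,a]=r_x[k_x,a]r_x$, and this vanishes unless
$x\in-\Lambda_L$. By \eqref{eqOrth}, $\beta=e^{\delta_k}$ satisfies
$|\beta|\le2^{\nu+1}\eps$.

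In the GNS representation of $\psi\circ E$, the cyclic vector lies in
the subspace fixed by all $p_x$, $x\in L\Z^\nu$. For $x\in L\Z^\nu$, the
operator $k_x$ preserves this subspace and acts on it as $H_x$. Every
other $x'$ is within distance $L/2$ of a point of $L\Z^\nu$, so $k_{x'}$
vanishes on the subspace by Lemma \ref{LemMarker}(1). Passing to the
limit of the finite-volume evolutions, we obtain
\[
\psi\circ E\circ\beta(\lambda_{lt}(a))=\psi(e^{ih}ae^{-ih}),
\qquad a\in\A_{\Lambda_l},
\]
for every cell $lt+\Lambda_l$ outside $\Sigma$. Therefore
$\psi^w\circ\beta$ agrees on $\A_B$ with the average in the theorem, up
to an error $2(2/j)^\nu+O(1/l)$ in norm. Take $\rho=\rho'\circ\beta$,
where $\rho'\in Z_\eps(\psi)$ is the state given by Lemma
\ref{LemWrite}.
\end{proof}

\section{The conjugacy theorem}\label{Conj}

We now come to the main results.

\begin{theorem}\label{ThmMain}
Let $\psi$ and $\psi'$ be shielded states. The following conditions are
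equivalent.
\begin{enumerate}
\item $s(\psi)=s(\psi')$.
\item $\psi$ and $\psi'$ are conjugate.
\item $\psi'=\psi\circ\alpha$ for an automorphism $\alpha$ which is a
pointwise norm limit of elements of $\cG_0$.
\end{enumerate}
Moreover, the states conjugate to $\psi$ form a residual subset of
$\cS_{s(\psi)}$.
\end{theorem}

\begin{theorem}\label{ThmEndo}
Let $\psi$ be locally determined, and let $\omega$ be any invariant pure
state. There is an equivariant unital endomorphism $\alpha$ with
$\omega=\psi\circ\alpha$ if and only if $s(\omega)\ge s(\psi)$.
\end{theorem}

An invariant pure product state $\omega_0$ is of the kind (c) and has
mean entropy zero. With Theorem \ref{ThmShield} we therefore obtain:

\begin{corollary}\label{CorProd}
\leavevmode
\begin{enumerate}
\item A unique ground state, or an invariant gapped ground state, of an
invariant finite-range interaction is conjugate to $\omega_0$ if and
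only if its mean entropy is zero.
\item Every invariant pure split state of the chain is conjugate to
$\omega_0$.
\item The conjugacy class of $\omega_0$ is residual in $\cS$.
\item Every invariant pure state is $\omega_0\circ\alpha$ for an
equivariant unital endomorphism $\alpha$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{RemEx}
The critical $XX$ chain has a unique ground state \cite{ArMa85}. Its
entropy grows logarithmically \cite{JiKo04}, so it is conjugate to a
product state, although it is not split \cite{KMSW06}. The toric code
state, with $\nu=2$ and $d=4$, is of the kind (c) \cite{AFH07}. A square
of side $L$ contains $2L^2$ qubits and $2L^2-O(L)$ independent
stabilizers, so this state has mean entropy zero and is conjugate to a
product state too.
\end{remark}

Both theorems will be deduced from the following statement.

\begin{proposition}\label{ProLocal}
\leavevmode
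\begin{enumerate}
\item Let $\omega\in\cS$ be pure and $\eps>0$. There is an open
neighbourhood $\cU$ of $\omega$ in $\cS$ such that
$\varphi\in Z_\eps(\psi)$ whenever $\psi,\varphi\in\cU$, $\psi$ is
shielded, and $s(\varphi)\ge s(\psi)$.
\item The $\cG_0$-orbit of a shielded state $\psi$ is dense in
$\cS_{s(\psi)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $\eps'=\eps/(2^{\nu+4}\pi)$. Let $m,\eps_1$ be given by Theorem
\ref{ThmInter} for $\eps'$. Let $B_0,\delta_0$ be given by Proposition
\ref{ProCont} for $\omega$, $m$ and $\eps_1/3$, and set
\[
\cU=\{\rho\in\cS:\|(\rho-\omega)|_{\A_{B_0}}\|<\delta_0\}.
\]
Let $\psi,\varphi$ be as stated. Since $Z_\eps(\psi)$ is closed, we may
mix $\varphi$ with a small multiple of $\tr$ and assume that
$s(\varphi)>s(\psi)$. Fix a finite set $B\supset B_0\cup\{0\}$ and
$0<\eta<\frac14$. We shall find a state in $Z_\eps(\psi)$ which agrees
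with $\varphi$ on $\A_B$ up to $(4\nu+4)\eta$.

Put $\kappa=\min(\eta,\eps'^2\eta^\nu)$. Choose $l_0$ so that
$y+B\subset\Lambda_{l_0}$ for all but a fraction $\kappa/3$ of the
points $y\in\Lambda_{l_0}$. Choose $j\ge3$ and $s_1,s_2$ with
\[
(2/j)^\nu\le\kappa/3,\qquad
s(\psi)<s_1<s_2<(1-(2/j)^\nu)s(\varphi),
\]
and choose $n\ge\max(|B|,2/\eps')$. Let $l\to\infty$ through multiples
of $l_0$. Put $L=j^2l$, $\Lambda=\Lambda_L$ and $N=L^\nu$, and let $w$
be a marker for $\psi$.

\emph{Two subspaces.} Let $G_L$ and $P=P_L$ be as in \eqref{eqShield}.
By Lemma \ref{LemSM} we may assume that $P$ has rank at most $e^{s_1N}$.
Let $V_0$ be the inclusion of $\cK=P\cH_\Lambda$ in $\cH_\Lambda$.

Tile $\Lambda\setminus\Sigma$ by cubes of side $l_0$. Let $\rho_L$ be
the product of the restrictions of $\varphi$ to these cubes, the pure
state $w$ on $\Sigma$, and the trace outside $\Lambda$. Each cube has
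entropy at least $l_0^\nu s(\varphi)$. By the law of large numbers, we
can cut off the large eigenvalues of the density matrix of $\rho_L$ on
$\Lambda$ and renormalize, to obtain a density matrix $\rho'_L$ at trace
distance $o(1)$ from it, with $\|\rho_L'\|\le e^{-s_2N}$ and with range
in $p\cH_\Lambda$. Apply Lemma \ref{LemCode} to $\rho'_L$ and the
$(d^2+1)^N$ elementary tensors $u$ whose factors are matrix units or
$\one$. For some $c>0$ and all large $l$ we get an isometry
$V_1\colon\cK\to p\cH_\Lambda$ with
$\|V_1^*uV_1-\Tr(\rho_L'u)\one\|\le e^{-cN}$ for all $u$. An $m'$-test
on $\Lambda$ is a sum of at most $(d^2N)^{m'}$ terms $u\otimes Y$ with
$\|Y\|\le1$. So for each $m'$, uniformly over $m'$-tests $X$ on
$\Lambda$,
\begin{equation}\label{eqV1}
\|V_1^*XV_1-\one\otimes\rho_L(X)\|\longrightarrow0 .
\end{equation}

Let $G$ be the set of those $y\in G_L$ for which $y+B$ lies in one of
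the cubes tiling $\Lambda\setminus\Sigma$. For large $l$ we have
$|\Lambda\setminus G|\le\kappa N$. If $y\in G$, then
$\rho_L\circ\lambda_y=\varphi$ on $\A_B$. Proposition \ref{ProCont},
applied to $\rho_L$ and to $\psi$, gives
$\|\rho_L(X)-\psi(X)\|\le2\eps_1/3$ for all $m$-tests on $G$. By
\eqref{eqShield} and \eqref{eqV1}, Theorem \ref{ThmInter} applies for
large $l$. With $W=V_1V_0^*$, it yields a contraction $T\in\A_\Lambda$
such that
\begin{equation}\label{eqT}
TP=W=pW,\qquad\partial_y(T)\le\eps'\quad(y\in G).
\end{equation}
By \eqref{eqV1} we also have, uniformly over $y\in G$ and contractions
$a\in\A_B$,
\begin{equation}\label{eqW}
\|W^*\lambda_y(a)W-\varphi(a)P\|\longrightarrow0 .
\end{equation}

\emph{Removing the exceptional sites.} Put $k=gT$. Then $kP=W$. Also
$\partial_y(k)$ is at most $2\eps'$ on $G$, at most $2$ on
$\Lambda\setminus G$, and zero elsewhere. With
$I=\Lambda_{\lceil\eta L\rceil}$ define
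\[
K=|I|^{-1/2}\Bigl(\sum_{x\in I}k_x\Bigr)\Bigl(\one-\sum_{x\in I}g_x\Bigr),
\qquad h=\frac\pi2(K+K^*).
\]
By \eqref{eqOrth}, both $|I|^{-1/2}\sum k_x$ and $\one-\sum g_x$ are
contractions, and for \emph{every} site $y$
\[
\partial_y(K)\le\Bigl(4\eps'^2+\frac{4\kappa N}{|I|}\Bigr)^{1/2}+\frac2n\le4\eps'.
\]
Thus $\|h\|\le\pi$, $\partial(h)\le4\pi\eps'=2^{-\nu-2}\eps$, and
$h\in\A_{\Lambda_{L'}}$ with $L'=L+\lceil\eta L\rceil$.

\emph{The action on $\psi$.} Let $\Psi$ be the GNS vector of $\psi$, and
put $\Phi=|I|^{-1/2}\sum_{x\in I}W_x\Psi$. The projection
$\bar r=\sum_{x\in I}r_x$ satisfies $\bar r\Psi\to0$ by Lemma
\ref{LemMarker}(2). Since $K^*=K^*\bar r$, we get $K^*\Psi\to0$. Since
$\sum g_x$ fixes $\Phi$, we get $K\Phi=0$. Orthogonality of the $r_x$
gives $\|\Phi\|^2=\psi(P)\to1$ and
\[
\|K\Psi-\Phi\|\le\|\bar r\Psi\|+\psi(\one-P)^{1/2}\longrightarrow0 .
\]
As $K$ is a contraction, $K^*\Phi-\Psi\to0$ as well. So $\Psi\pm\Phi$
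are approximate eigenvectors of $h$ with eigenvalues $\pm\pi/2$, and
$e^{-ih}\Psi+i\Phi\to0$.

Let $a\in\A_B$ be a contraction. Since $n\ge|B|$, we have
$W_{x'}^*\lambda_y(a)W_x=0$ for distinct $x,x'\in I$. Hence, uniformly
in $y$ and $a$,
\[
\psi\bigl(e^{ih}\lambda_y(a)e^{-ih}\bigr)
=\frac1{|I|}\sum_{x\in I}\psi(W^*\lambda_{y-x}(a)W)+o(1).
\]
For each $x\in I$, the fraction of the points $y\in\Lambda_{L'}$ with
$y-x\in G$ is $|G|/L'^\nu\ge1-(2\nu+1)\eta$. By \eqref{eqW}, the average
of the left side over $y\in\Lambda_{L'}$ is therefore within
$(4\nu+2)\eta+o(1)$ of $\varphi(a)$. Theorem \ref{ThmImpl}, applied to
$h$ on $\Lambda_{L'}$, now gives the required state in $Z_\eps(\psi)$.

(2) The neighbourhood $\cU$ was used only to obtain \eqref{eqT}. With
$\eps'=2$ we can take $T=W$. The argument then applies to every
$\varphi\in\cS_{s(\psi)}$.
\end{proof}

Fix $t\geq0$. By Lemma \ref{LemEnt}, $\cG_0$ acts on $\cS_t$. Call
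$\psi\in\cS_t$ \emph{typical} if its orbit is dense in $\cS_t$ and each
$Z_\eps(\psi)$ is a neighbourhood of $\psi$ in $\cS_t$. If $\psi$ is
typical and $\gamma\in\cG_0$, then $\psi\circ\gamma$ is typical, because
$|\gamma^{-1}\beta\gamma|\to0$ as $|\beta|\to0$. The next lemma is the
intertwining argument of \cite{BrKi00,KOS03}, followed by a standard
category argument; compare \cite{KeRo07}.

\begin{lemma}\label{LemTyp}
Any two typical states of $\cS_t$ are related as in Theorem
\textup{\ref{ThmMain}(3)}. If there is a typical state, then the typical
states are residual in $\cS_t$.
\end{lemma}

\begin{proof}
Let $\psi,\psi'$ be typical. Put $\psi_n=\psi$ for even $n$ and
$\psi_n=\psi'$ for odd $n$, and fix a metric on $\cS_t$. We construct
$\alpha_n\in\cG_0$, numbers $\eps_n>0$, and a decreasing sequence of
open sets $\cU_n\subset\cS_t$ of diameter at most $2^{-n}$, such that
\begin{enumerate}
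\item[(i)] $|\beta|\le\eps_n$ implies $\|\beta(a)-a\|\le2^{-n}\|a\|$ for
$a\in\A_0\cup\alpha_n^{-1}(\A_0)$;
\item[(ii)] $\psi_n\circ\alpha_n\in\cU_n\subset Z_{\eps_n}(\psi_n\circ\alpha_n)$;
\item[(iii)] $\alpha_{n+2}=\alpha_n\beta_n$ with $|\beta_n|\le\eps_n$.
\end{enumerate}
Take $\alpha_0=\operatorname{id}$. Once $\alpha_n$ is chosen, with
$\psi_n\circ\alpha_n\in\cU_{n-1}$ if $n\ge1$, we can choose $\eps_n$ and
then $\cU_n$, because $\psi_n\circ\alpha_n$ is typical. Density of the
orbit of $\psi'$ provides $\alpha_1$. Since
$\cU_{n+1}\subset Z_{\eps_n}(\psi_n\circ\alpha_n)$, there is $\beta_n$
as in (iii) with $\psi_n\circ\alpha_n\beta_n\in\cU_{n+1}$. This
completes the construction. By (i) and (iii), the four sequences
$\alpha_{2n}^{\pm1}$, $\alpha_{2n+1}^{\pm1}$ converge on $\A_0$, hence
pointwise on $\A$. So $\alpha=\lim\alpha_{2n}$ and
$\alpha'=\lim\alpha_{2n+1}$ are automorphisms. By (ii),
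$\psi\circ\alpha=\psi'\circ\alpha'$, and
$\alpha\alpha'^{-1}=\lim\alpha_{2n}\alpha_{2n+1}^{-1}$ is the required
automorphism.

For the second statement let $\psi$ be typical. Let $\cV$ run through a
countable base of nonempty open subsets of $\cS_t$, and let $\eps$ run
through $1,\frac12,\frac13,\dots$. The sets
\[
\mathcal O(\cV,\eps)=\{\rho\in\cS_t:\rho\circ\beta\in\cV
\text{ for some }\beta\in\cG_0\text{ with }|\beta|\le2\eps\}
\]
are open, so their boundaries are nowhere dense. The union
$\mathcal N_\eps$ of the interiors of the sets $Z_\eps(\psi\circ\gamma)$,
$\gamma\in\cG_0$, is open and dense. It suffices to show that a state
$\rho$ which lies in every $\mathcal N_\eps$, and in none of these
boundaries, is typical.

The set $\mathcal O(\cV,1)$ contains the orbit of $\psi$, so it is dense
and therefore contains $\rho$. Thus the orbit of $\rho$ is dense. Next,
$\rho$ lies in the interior $\cU$ of some $Z_\eps(\psi\circ\gamma)$. If
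$\cV\subset\cU$, then $\mathcal O(\cV,\eps)$ contains every
$\psi\circ\gamma\beta$ with $\beta\in\cG_0$ and $|\beta|\le\eps$. Hence
$\rho$ lies in the closure of $\mathcal O(\cV,\eps)$, and so in
$\mathcal O(\cV,\eps)$ itself. It follows that
$\cU\subset Z_{2\eps}(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{ThmMain}}]
(3) $\Rightarrow$ (2) is clear, and (2) $\Rightarrow$ (1) is Lemma
\ref{LemEnt}. By Proposition \ref{ProLocal} with $\omega=\psi$, a
shielded state $\psi$ is typical in $\cS_{s(\psi)}$. Lemma \ref{LemTyp}
now gives (1) $\Rightarrow$ (3) and the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{ThmEndo}}]
Necessity is Lemma \ref{LemEnt}. Conversely, let $s(\omega)\ge s(\psi)$.
Let $\cU_n$ be the neighbourhoods of $\omega$ given by Proposition
\ref{ProLocal}(1) for $\eps=2^{-n}$, shrunk so that their diameters tend
to zero. By Proposition \ref{ProLocal}(2) there is $\alpha_1\in\cG_0$
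with $\psi\circ\alpha_1\in\cU_1$. Suppose that
$\psi\circ\alpha_n\in\cU_n$. This state is shielded by Theorem
\ref{ThmShield}, and its mean entropy is $s(\psi)$. Hence
$\omega\in Z_{2^{-n}}(\psi\circ\alpha_n)$, and we can choose
$\alpha_{n+1}=\alpha_n\beta_n\in\cG_0$ with $|\beta_n|\le2^{-n}$ and
$\psi\circ\alpha_{n+1}\in\cU_{n+1}$. The sequence $\alpha_n$ converges
on $\A_0$, hence pointwise on $\A$, to an equivariant unital
endomorphism $\alpha$ with $\psi\circ\alpha=\omega$.
\end{proof}

\section{Remarks on locality and on general pure states}\label{Remarks}

An equivariant automorphism maps $\A_0$ into $\A$, so the image of a
spin is a norm limit of local operators. In Theorem \ref{ThmMain} this
approximation must sometimes be slow. Indeed, if
$\alpha(\A_0)\subset\A^\infty$, then the correlations of
$\omega_0\circ\alpha$ decay faster than every power, and this fails for
the $XX$ chain. So there is no conflict with the theory of gapped
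phases, in which the automorphisms have rapidly decaying tails
\cite{BMNS12}. Theorem \ref{ThmMain} shows that such a decay condition
is indispensable there: translation symmetry alone does not separate
critical or topologically ordered states from product states.

Liu and van Luijk \cite[Theorem 2.2]{LiLu26} show that an invariant pure
state of the chain has mean entropy zero if and only if the two
half-chain algebras are each other's commutants. This duality is the
subject of \cite[Lemma 7.8]{BJKW00}. Combining their result with Theorem
\ref{ThmMain}, a shielded state of the chain satisfies it exactly when
it is conjugate to a product state.

Finally, the hypothesis that $\psi$ is shielded entered only through
\eqref{eqShield} in the proof of Proposition \ref{ProLocal}. It is
needed for the state which is moved, but not for the state which is
approached. This is why Theorem \ref{ThmEndo} holds for all invariant
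pure states $\omega$, whereas Theorem \ref{ThmMain} has a hypothesis on
both states. We have not been able to decide whether every invariant
pure state of mean entropy zero is conjugate to a product state.

\end{document}
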